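# CLASSIFICATION OF IRREDUCIBLE AND UNITARY REPRESENTATIONS OF QUANTUM REAL SIMPLE LIE GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_{\mathbb R}$ be a noncompact real form of a simply connected simple complex group, and let $q>0$, $q\ne1$. We classify the irreducible representations of its quantization $U_q(\mathfrak g_{\mathbb R})$, whose maximal compact subalgebra is the nonstandard algebra $U'_q(\mathfrak k)$. The category of Harish-Chandra modules splits into parts indexed by the points of a closed alcove. Each part is equivalent to the category of Harish-Chandra modules with real infinitesimal character of a reductive subgroup of $G_{\mathbb R}$. The equivalence preserves unitarity in both directions. This gives, in particular, the unitary duals of the quantum groups $SL(n,\mathbb R)$ and $Spin(n,1)$.

## 1. Introduction

Representations of a real semisimple group are studied by restricting them to a maximal compact subgroup. For quantum groups there is an obstacle: the Drinfeld–Jimbo algebra $U_q(\mathfrak g)$ usually does not contain $U_q(\mathfrak k)$. The algebra $U'_q(\mathfrak{so}_n)$ of Gavrilik and Klimyk [11] does embed into $U_q(\mathfrak{sl}_n)$ as a coideal [20], and Letzter [19] constructed such a coideal $U'_q(\mathfrak k)$ for every symmetric pair.

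Iorgov and Klimyk [13] classified the finite dimensional irreducible representations of $U'_q(\mathfrak{so}_n)$. Another proof is in [28], other pairs are treated in [16, 24, 27], and roots of unity in [23]. All these results concern the compact subgroup. One of the original purposes of the nonstandard algebras, however, was the representation theory of noncompact quantum groups, such as the Lorentz groups.

A quantization $U_q(\mathfrak g_{\mathbb R})\supset U'_q(\mathfrak k)$ of an arbitrary real form was introduced by De Commer and Dzokou Talla [4, 5]. The closest earlier results on representations are these.

1. For $SL(2,\mathbb R)$, the irreducible unitary representations were classified in [5].

2. For complex groups the algebra is a Drinfeld double. Its irreducible modules are known from the work of Joseph and Letzter (see [26]). Arano [1] compared a large part of its unitary dual with the classical one, and obtained the whole dual in type A.

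3. Letzter [18] introduced Harish-Chandra modules for the related pair $(U_q(\mathfrak g),U'_q(\mathfrak k))$ and determined the finite dimensional spherical ones.

To our knowledge, no classification was known for a noncompact real form of a simple complex group other than $SL(2,\mathbb R)$.

This paper gives the classification for all of them. Let $\Xi$ be the closed alcove of the restricted root system. For $\xi\in\Xi$, let $G_\xi$ be the centralizer of $\exp 2\pi i\xi$ in $G_{\mathbb R}$. We prove that the Harish-Chandra modules of $U_q(\mathfrak g_{\mathbb R})$ form a category equivalent to
$$
\bigoplus_{\xi\in\Xi}\ \{\text{Harish-Chandra modules of }G_\xi\text{ with real infinitesimal character}\},
$$
and that unitary modules correspond to unitary modules (Theorems 3 and 4). The classical unitary dual has the same description with the Weyl chamber in place of the alcove [15, Theorem 16.10]. So quantization replaces the chamber by the alcove, and the extra wall carries additional series of representations.

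The functor is the holonomy of a Knizhnik–Zamolodchikov (KZ) equation on an interval with two reflecting ends. KZ equations with reflections go back to Cherednik [3]. The case of one reflecting end is related to $U'_q(\mathfrak k)$ by the work of Enriquez [9] and of De Commer, Neshveyev, Tuset and Yamashita [6, 7]; see also [2]. We verify the defining relations by Drinfeld's method of asymptotic zones [8]. Irreducibility follows from a form of the classical Fuchs relation for subsystems of a Fuchsian system. Exhaustion follows from a comparison of universal spherical modules.

The scope is as follows. We use the standard parameters of $U'_q(\mathfrak k)$, and admit only those $U'_q(\mathfrak k)$-types that occur in finite dimensional $U_q(\mathfrak g)$-modules. This corresponds to the linear group $G_{\mathbb R}$. The algebras $U'_q(\mathfrak{so}_{r,s})$ of [11] are a different quantization and are not treated. Our description of the unitary dual is explicit to the extent that the classical unitary duals of the groups $G_\xi$ are known.

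Throughout, $q=e^h$ with $h$ real and nonzero, and $\hbar=h/\pi i$. Thus $\hbar$ is purely imaginary.

## 2. The algebra $U_q(\mathfrak g_{\mathbb R})$

Let $G$ be a simply connected simple complex group with compact form $G_c$. Let $\theta\neq1$ be an involution of $G$ preserving $G_c$. Put $K=G^\theta$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $G_{\mathbb R}$ be the real form with Cartan involution $\theta$. The invariant form $(\cdot,\cdot)$ on $\mathfrak g$ is normalized so that short roots have square length 2.

Let $U=U_q(\mathfrak g)$, with the compact $*$-structure. Let $B=U'_q(\mathfrak k)$ be Letzter's right coideal $*$-subalgebra with the standard parameters, that is, the "no-parameter" coideal of [6, 7]. For $G_{\mathbb R}=SL(n,\mathbb R)$ it is $U'_q(\mathfrak{so}_n)$.

Let $\mathcal C_q$ be the category of finite dimensional $U$-modules of type 1, with simple objects $W_\lambda$. Let $\mathcal M_q$ be the category of direct summands of their restrictions to $B$. It is semisimple, and $N\otimes W\in\mathcal M_q$ for $N\in\mathcal M_q$, $W\in\mathcal C_q$. The trivial module is denoted by $\mathbf 1$.

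The highest weights of $G$-modules with a nonzero $K$-fixed vector form a free monoid $\Lambda$. Its generators are $\omega_1,\dots,\omega_r$, where $r$ is the real rank. We use two known facts.

**(A)** *The space $W_\lambda^B$ has dimension 1 for $\lambda\in\Lambda$, and is zero otherwise* [18, 19].

This holds for every $q>0$. Indeed, the highest vector is $B$-cyclic, so an invariant functional is determined by its value there. If that value is nonzero, then $\theta\lambda=-\lambda$, and restriction to $U_q(\mathfrak{sl}_2)$ shows that $\langle\lambda,\alpha_j^\vee\rangle$ is even whenever $\theta\alpha_j=-\alpha_j$. These conditions define $\Lambda$. Existence passes from generic $q$ to all $q>0$ by continuity.

**(B)** *The projection $W_\mu\otimes W_\lambda\to W_{\mu+\lambda}$ kills no nonzero tensor of the form $v\otimes w$* [14, §9.1].

For $\eta\in\mathrm{Hom}_B(W,\mathbf 1)$ and $w\in W$, put $f_{\eta,w}(z)=\eta(zw)$, $z\in U$. These matrix elements span the algebra $\mathcal A$ of functions on the quantum space $K\backslash G$. The algebra $U$ acts on it by $zf_{\eta,w}=f_{\eta,zw}$, and its involution is $f^*(z)=\overline{f(S(z^*))}$.

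The algebra $U_q(\mathfrak g_{\mathbb R})$ of [4, 5] is the cross product of $B$ and $\mathcal A$, up to the choice of left and right conventions. A *representation* of it is a left $B$-module and right $\mathcal A$-module $X$ which is a direct sum of objects of $\mathcal M_q$ and satisfies
$$
b(xf)=\sum(b_{(1)}x)(b_{(2)}f),\qquad b\in B,\ x\in X,\ f\in\mathcal A. \tag{1}
$$
It is a *Harish-Chandra module* if it is finitely generated and contains each irreducible $B$-module with finite multiplicity. A Hermitian form on $X$ is *invariant* if $b^*$ and $f^*$ act as the adjoints of $b$ and $f$. We call $X$ *unitary* if it has a positive definite invariant form.

## 3. The groups $G_\xi$ and their representations

This section collects classical facts, for which we refer to [12, 15].

Let $\mathfrak a\subset\mathfrak p$ be a Cartan subspace with real form $\mathfrak a_{\mathbb R}\subset\mathfrak g_{\mathbb R}$. We identify $\mathfrak a$ with $\mathfrak a^*$. Let $M=Z_K(\mathfrak a)$, and let $\Sigma\supset\Sigma^+$ be the restricted roots, with root spaces $\mathfrak g^\alpha$. Put
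$$
\Xi=\{\xi\in\mathfrak a_{\mathbb R}:\ 0\le\alpha(\xi)\le1\ \text{ for all }\alpha\in\Sigma^+\},\qquad a_\xi=\exp\pi i\xi\in G_c .
$$
The $K$-orbits of the points $Ka_\xi\in K\backslash G$, $\xi\in\Xi$, are closed and pairwise distinct [12, 21].

The centralizer $G_\xi$ of $a_\xi^2$ in $G_{\mathbb R}$ is the group of real points of a connected reductive group. Its complexified Lie algebra is $\mathfrak g_\xi=\mathfrak k_\xi\oplus\mathfrak p_\xi$, and its complexified maximal compact subgroup is
$$
K_\xi=Z_K(a_\xi^2)=K\cap a_\xi Ka_\xi^{-1}\supset M .
$$
Its restricted roots are $\Sigma_\xi=\{\alpha:\alpha(\xi)\in\mathbb Z\}$, with Weyl group $\mathcal W_\xi$. We use the positive system
$$
\Sigma_\xi^+=\{\alpha>0:\alpha(\xi)=0\}\cup\{\alpha<0:\alpha(\xi)=-1\},
$$
and write $\rho_\xi$ for its half sum with multiplicities.

Let $\widetilde{\mathcal W}$ be the group generated by the reflections in the hyperplanes $\alpha=k$, $k\in\mathbb Z$. The alcove $\Xi$ is a fundamental domain for it on $\mathfrak a_{\mathbb R}$. Hence every point of $\mathfrak a/\widetilde{\mathcal W}$ can be written uniquely as
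$$
\hbar\nu-\xi,\qquad \xi\in\Xi,\quad \nu\in\mathfrak a_{\mathbb R}/\mathcal W_\xi. \tag{2}
$$
The $\widetilde{\mathcal W}$-invariant trigonometric polynomials form a polynomial ring in $r$ variables, and they identify $\mathfrak a/\widetilde{\mathcal W}$ with $\mathbb C^r$.

An infinitesimal character is *real* if it lies in the real span of the weights of $G$. Let $\mathcal H_\xi$ be the category of $(\mathfrak g_\xi,K_\xi)$-modules of finite length whose composition factors have real infinitesimal characters. It is stable under Hermitian duality and under tensoring with finite dimensional $G$-modules.

Let $I_\xi(\nu)$, $\nu\in\mathfrak a$, be the spherical principal series of $G_\xi$. Its spherical composition factor $J_\xi(\nu)$ determines, and is determined by, the orbit $\mathcal W_\xi\nu$. Put $P_\xi=U(\mathfrak g_\xi)\otimes_{U(\mathfrak k_\xi)}\mathbb C$. The theorems of Harish-Chandra and of Kostant and Rallis [17] give the following.

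**(C)** *The ring $D_\xi=\mathrm{End}\,P_\xi$ is isomorphic to $\mathbb C[\mathfrak a]^{\mathcal W_\xi}$. For a finite dimensional $K_\xi$-module $L$, the space $\mathrm{Hom}_{K_\xi}(L,P_\xi)$ is a free $D_\xi$-module of rank $\dim L^M$.*

## 4. Associators and module functors

Let $\mathfrak s\subset\mathfrak g$ be a subalgebra on which the form is nondegenerate, with dual bases $X_k$, $X^k$. For an $\mathfrak s$-module $Y$ put
$$
x_Y=\sum X^k\otimes X_k|_Y\in\mathfrak s\otimes\mathrm{End}\,Y .
$$
For $T\in\mathrm{End}\,\mathfrak g$, the operator $(x_Y,Tx_Z)$ is obtained by pairing the first factors and multiplying the second. Thus $c^{\mathfrak s}_Y=(x_Y,x_Y)$ is the Casimir operator. We write $x_j$ for $x_{W_j}$. For a $K$-module $N$ and a $G$-module $W$ put
$$
b_{N,W}=2(x_W,x_N)+\tfrac12(x_W,\theta x_W)=c^{\mathfrak k}_{N\otimes W}-c^{\mathfrak k}_N-\tfrac12c^{\mathfrak g}_W. \tag{3}
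$$

Consider an equation $f'=\hbar H(y)f$ on $0<y<1$. Suppose that $H$ has simple poles at $0$ and $1$, with diagonalizable residues $b_0,b_1$ having real eigenvalues. Since $\hbar$ is imaginary, there are no resonances. Every solution has the form
$$
f(y)=\Gamma_0(y)\,y^{\hbar b_0}f_0=\Gamma_1(y)\,(1-y)^{\hbar b_1}f_1, \tag{4}
$$
where $\Gamma_j$ is the unique holomorphic matrix near $j$ with this property and $\Gamma_j(j)=1$. We call the map $f_0\mapsto f_1$ the *holonomy* of $H$. It preserves any Hermitian form for which all $H(y)$, $0<y<1$, are self-adjoint.

Let $\mathcal C$ be Drinfeld's category [8]. It consists of the finite dimensional $G$-modules. Its associator is the holonomy of $(x_1,x_2)/w+(x_2,x_3)/(w-1)$, and its two mutually reverse braidings are $\mathrm{flip}\circ e^{\pm h(x_1,x_2)}$.

Let $\mathcal M$ be the category of finite dimensional $K$-modules. It is a right module category over $\mathcal C$ [6, 9]. Its associator $\Psi:(N\otimes W_1)\otimes W_2\to N\otimes(W_1\otimes W_2)$ is the holonomy of
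$$
\frac{b_{N,W_1}}{w}+\frac{(x_1,x_2)}{w-1}+\frac{(x_1,\theta x_2)}{w+1}. \tag{5}
$$
Both associators are unitary and real analytic in $h\in\mathbb R$. For the standard parameters, the comparison theorem of [7] reads as follows.

**(D)** *Over $\mathbb C[[h]]$, the pairs $(\mathcal C,\mathcal M)$ and $(\mathcal C_q,\mathcal M_q)$ are equivalent, by an equivalence which is the identity modulo $h$.*

We need this for numerical $q$.

**Proposition 1.** *For every real $h$ the two pairs are unitarily equivalent. The equivalence preserves the highest weights in $\mathcal C$ and the object $\mathbf 1\in\mathcal M$.*

*Proof.* The modules $W_\lambda$ can be realized on fixed Hilbert spaces so that the generators of $U$ and $B$ depend analytically on $h\in\mathbb R$. Here we use $(K_\mu-1)/h$ in place of the Cartan generators $K_\mu$. By (A) and duality, $\dim\mathrm{Hom}_B(W,W')$ does not depend on $h$, so these spaces form analytic bundles. Locally in $h$ we can therefore choose the minimal projections of the $C^*$-algebras $\mathrm{End}_B(W)$ analytically. This labels the simple objects of $\mathcal M_q$ by the irreducible $K$-modules.

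Choose, locally in $h$, analytic orthonormal bases in the multiplicity spaces of all tensor products of two simple objects. Each pair of categories is then described by a countable family of unitary matrices, the blocks of its two associators. We must show that the two families differ by a unitary change of bases.

Take a finite subfamily $T$. The changes of bases act on it through a finite product of unitary groups. Let $p(T,T^*)$ be a polynomial invariant of this action. Since $T^*=T^{-1}$, it equals $p(T,T^{-1})$, which is invariant under all invertible changes of bases. For each pair of categories, its value is an analytic function on $\mathbb R$. By (D) the two functions have the same Taylor series at $0$, so they coincide.

Polynomial invariants separate the orbits of a compact group. Hence the required change of bases exists for every finite subfamily. By Tychonoff's theorem it exists for the whole family. ∎

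From now on we identify the two pairs. A *module functor* is a linear functor $F$ from $\mathcal M$ to direct sums of objects of $\mathcal M$, together with natural isomorphisms $u_{N,W}:F(N\otimes W)\to F(N)\otimes W$. These must satisfy $u_{N,\mathbf 1}=1$ and
$$
u_{N,W_1\otimes W_2}\,F(\Psi)=\Psi\,(u_{N,W_1}\otimes1)\,u_{N\otimes W_1,W_2}. \tag{6}
$$
An *invariant form* on $F$ is a family of Hermitian forms on the spaces $F(N)$, invariant under $K\cap G_c$, such that $F(\phi^*)$ is adjoint to $F(\phi)$ and every $u_{N,W}$ is isometric.

**Proposition 2.** *The assignment $F\mapsto X=F(\mathbf 1)$, with*
$$
xf_{\eta,w}=F(\eta)\,u_{\mathbf 1,W}^{-1}(x\otimes w), \tag{7}
$$
*is an equivalence from module functors to representations of $U_q(\mathfrak g_{\mathbb R})$. It matches invariant forms, and positive ones with positive ones.*

*Proof.* We work in $\mathcal M_q$. Since $\mathrm{Hom}_U(W,\mathcal A)=\mathrm{Hom}_B(W,\mathbf 1)$, the algebra $\mathcal A$ is the internal endomorphism algebra of the generator $\mathbf 1$. The first assertion is then the standard description of module functors [10, §§7.10–7.11]. The inverse sends $X$ to the functor with $F(W)=X\otimes W$, extended to direct summands.

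Every $B$-morphism between objects of $\mathcal C_q$ is a composition of $U$-morphisms and a morphism $\eta\otimes1$. So a $B$-invariant form on $X$ extends to an invariant form on $F$ exactly when $F(\eta^*)$ is adjoint to $F(\eta)$ for all $\eta$.

Let $w_j$ be an orthonormal basis of $W$. Factoring $\eta^*$ through the coevaluation gives
$$
uF(\eta^*)x=\sum_j xf_{\eta,w_j}^*\otimes w_j .
$$
Hence the condition says that $f^*$ is adjoint to $f$. The statement on positivity is clear. ∎

The same proposition holds at $h=0$, with $\mathcal A=\mathbb C[K\backslash G]$.

For $W\in\mathcal C$, the functor $N\mapsto N\otimes W$ is a module functor. Its structure map is
$$
\gamma=\Psi^{-1}(1\otimes\beta)\Psi:(N\otimes W_1)\otimes W\to(N\otimes W)\otimes W_1,
$$
where $\beta$ is the braiding in which $W$ passes $W_1$ through the upper half plane. Composing with $F$, we obtain a module functor
$$
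(F\cdot W)(N)=F(N\otimes W).
$$
This is an action of the rigid category $\mathcal C$. Therefore the operations $\cdot\,W$ and $\cdot\,W^*$ are adjoint on both sides.

## 5. Auxiliary propositions

Fix $\xi\in\Xi$, and put $a=a_\xi$, $t=\mathrm{Ad}(a^2)$, $\theta'=t\theta$. The fixed group of the involution $\theta'$ is $K'=aKa^{-1}$. Conjugation by $a$ identifies $K$-modules with $K'$-modules. Under this identification, the operator $a$ on a $G$-module $W$ carries $W|_K$ to $W|_{K'}$.

Define $R(y)\in\mathrm{End}\,\mathfrak g$ on the eigenspace $t=e^{2\pi is}$ by
$$
R(y)=\frac\pi2\,\frac{e^{\pi i(s-1/2)y}}{\sin(\pi y/2)}\quad(0<s<1),\qquad R(y)=\frac\pi2\cot\frac{\pi y}2\quad(s=0).
$$
Its poles are simple and lie at the even integers, and its residue at $0$ is $1$. For real $y$ it preserves the Lie algebra of $G_c$. Moreover,
$$
R(y+2)=tR(y),\qquad R(y)^{T}=\theta R(y)\theta=-R(-y). \tag{8}
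$$
As $\mathrm{Im}\,y\to\pm\infty$, it tends exponentially fast to $\mp\pi i/2$ times the projection onto $\mathfrak g_\xi$.

Let $V$ be a $(\mathfrak g_\xi,K_\xi)$-module of finite length, and let $p_V$ be the $\mathfrak p_\xi$-component of $x_V$. Take finite dimensional modules $N$ over $K$, $L$ over $K'$, and $W_1,\dots,W_m$ over $G$, where $m=1$ or $2$. On the finite dimensional space
$$
E=(L^*\otimes V\otimes N\otimes W_1\otimes\cdots\otimes W_m)^{K_\xi}
$$
define the operators
$$
\begin{aligned}
H_j={}&\sum_{k\ne j}\big(x_j,(R(y_j-y_k)+R(y_j+y_k)\theta)\,x_k\big)+\big(x_j,R(2y_j)\theta x_j\big)\\
&+2\big(x_j,R(y_j)x_N\big)+2\big(x_j,R(y_j-1)x_{L^*}\big)+\pi i\,(x_j,p_V).
\end{aligned} \tag{9}
$$
For $m=1$ we write $H(y)$. These operators are natural in all the modules.

**Proposition 3.** *The following statements hold for $m=2$. Their parts concerning only $H_1$ and $W_1$ also hold for $m=1$.*

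(a) *Each of the substitutions $(y_1,x_1)\mapsto(-y_1,\theta x_1)$ and $(y_1,x_1)\mapsto(2-y_1,\theta'x_1)$ changes the sign of $H_1$ and preserves $H_2$.*

(b) *At $y_1=y_2$ the residue of $H_1$ is $(x_1,x_2)$. The sum $H_1+H_2$ is regular there and equals the operator $H(y_2)$ for the module $W_1\otimes W_2$.*

(c) *At $y_1=0$ the residue of $H_1$ is $b_{N,W_1}$. The operator $H_2$ is regular there and equals $H(y_2)$ with $N$ replaced by $N\otimes W_1$. The same holds at $y_1=1$, with $K',\theta',L^*$ in place of $K,\theta,N$.*

(d) *As $\mathrm{Im}\,y_1\to+\infty$, the operator $H_2$ tends to $H(y_2)$ with $V$ replaced by $V\otimes W_1$, and*
$$
H_1\to\pi i\,d,\qquad d=\tfrac12\big(c^{\mathfrak g_\xi}_{V\otimes W_1}-c^{\mathfrak g_\xi}_V\big).
$$
*The convergence is exponential.*

*Proof.* Part (a) follows from (8) and the equalities $\theta x_N=x_N$, $\theta'x_{L^*}=x_{L^*}$, $\theta p_V=-p_V$.

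In (b), the terms containing $R(\pm(y_1-y_2))$ cancel in the sum by (8). Since $R(y)\theta$ is symmetric, the terms containing $\theta$ combine into $(x_1+x_2,R(2y_2)\theta(x_1+x_2))$.

In (c), the coefficient of $x_1$ in $H_2$ becomes $R(y_2)(1+\theta)$ at $y_1=0$, and $R(y_2-1)(1+\theta')$ at $y_1=1$. The residues are read off from (9).

In (d), this coefficient tends to $\pi i$ times the projection onto $\mathfrak p_\xi$, which gives the limit of $H_2$. Write $k_Y$ and $p_Y$ for the components of $x_Y$ in $\mathfrak k_\xi$ and $\mathfrak p_\xi$. The limit of $H_1/\pi i$ is
$$
-(k_1,\,k_2+k_N+k_{L^*})-\tfrac12(k_1,k_1)+\tfrac12(p_1,p_1)+(p_1,p_V).
$$
On $K_\xi$-invariant vectors, $k_2+k_N+k_{L^*}=-k_1-k_V$. Substituting this gives $d$. ∎

Every $G$-module is a summand of a module over $G\rtimes\langle\theta\rangle$. For such a module $W_1$, the substitutions for $x_1$ in (a) are conjugations by the operators
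$$
\vartheta_0=\theta|_{W_1},\qquad\vartheta_1=a\theta a^{-1}|_{W_1}.
$$
They act on $E$, and they generate a relatively compact group because they are unitary on $W_1$.

**Proposition 4.** *The system $\partial f/\partial y_j=\hbar H_jf$, $j=1,2$, is integrable.*

*Proof.* The equality $\partial H_1/\partial y_2=\partial H_2/\partial y_1$ follows from (8). It remains to show that $[H_1,H_2]=0$. Fix a generic $y_2$ and regard this commutator as a meromorphic function of $y_1$. We may assume that $\theta$ acts on $W_1$.

By Proposition 3(b) and naturality of $H$, the residue of $H_1$ at $y_1=y_2$ commutes with the value of $H_1+H_2$ there. So the commutator is regular at $y_2$. By (c) it is regular at $0$ and $1$ for the same reason. By (a) it is entire.

By (a) and (d) it is bounded, hence constant. Its limit at $i\infty$ is zero, because $d$ is an endomorphism of the $(\mathfrak g_\xi,K_\xi)$-module $V\otimes W_1$. ∎

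*Remark.* If $V\in\mathcal H_\xi$, the eigenvalues of $d$ are real. Then $e^{\pm hyd}$ grows at most polynomially in a vertical strip. By Proposition 3(d), every solution of $f'=\hbar H(y)f$ has a limit
$$
f_\infty=\lim_{y\to i\infty}e^{-hyd}f(y), \tag{10}
$$
and $f\mapsto f_\infty$ is an isomorphism. In particular, solutions grow at most polynomially as $\mathrm{Im}\,y\to+\infty$ in a vertical strip. By Proposition 3(a), the same holds as $\mathrm{Im}\,y\to-\infty$.

## 6. Construction of the representations

For $V$ as in Section 5 put
$$
F(N)=\mathrm{Ind}_{K_\xi}^{K'}(V\otimes N),
$$
regarded as a $K$-module. Let $u^0_{N,W}:F(N\otimes W)\to F(N)\otimes W$ be the projection formula isomorphism, followed by $a^{-1}$ on $W$.

The pair $(F,u^0)$ is a module functor at $h=0$. The corresponding $\mathbb C[K\backslash G]$-module consists of the sections of the homogeneous bundle with fibre $V$ over the $K$-orbit of the point $Ka$.

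For $m=1$ we have $E=\mathrm{Hom}_K(L,F(N\otimes W))$. The holonomy of $H(y)$ is natural in $L$, so it defines an automorphism $\mathrm{Hol}$ of $F(N\otimes W)$. Put
$$
u_{N,W}=u^0_{N,W}\circ\mathrm{Hol}. \tag{11}
$$

**Theorem 1.** *The pair $\Phi_\xi(V)=(F,u)$ is a module functor, and hence a representation of $U_q(\mathfrak g_{\mathbb R})$. The functor $\Phi_\xi$ is exact and faithful, and it commutes with Hermitian duality.*

*Proof.* To prove (6), consider the system of Proposition 4 on the triangle $0<y_1<y_2<1$. Blow up the corners $(0,0)$ and $(1,1)$. We obtain a pentagon, along whose sides the connection has logarithmic poles with normal crossings and imaginary exponents. Its vertices are the five zones

1. $y_1\ll y_2\ll1$;
2. $y_2-y_1\ll y_2\ll1$;
3. $y_2-y_1\ll1-y_1\ll1$;
4. $1-y_2\ll1-y_1\ll1$;
5. $y_1\ll1$ and $1-y_2\ll1$.

At each vertex there is a unique fundamental solution normalized, as in (4), by powers of the two small quantities listed. The transition between adjacent vertices is the holonomy of the equation induced on the side joining them [8].

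By Proposition 3(b), the side from 2 to 3 gives $u_{N,W_1\otimes W_2}$. By Proposition 3(c), the side from 1 to 5 gives $u_{N\otimes W_1,W_2}$, and the side from 5 to 4 gives $u_{N,W_1}\otimes1$. Here all spaces are identified by means of $u^0$.

On the side from 1 to 2, with coordinate $w=y_1/y_2$, the induced equation is (5). This side gives $F(\Psi)$.

On the side from 4 to 3, with $w=(1-y_2)/(1-y_1)$, we get equation (5) for the triple $(L^*,W_2,W_1)$. It acts on $(L^*\otimes F(N)\otimes W_1\otimes W_2)^K$. On this space $c^{\mathfrak k}_{L^*\otimes W_2}=c^{\mathfrak k}_{F(N)\otimes W_1}$. By (3), the difference $b_{L^*,W_2}-b_{F(N),W_1}$ is therefore a combination of Casimir operators of single factors. It commutes with the whole equation and does not affect the holonomy. So this side gives $\Psi$ for the triple $(F(N),W_1,W_2)$.

The pentagon is simply connected, and (6) follows.

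Induction from a reductive subgroup is exact and faithful, so $\Phi_\xi$ is too.

Let $V^\dagger$ be the Hermitian dual of $V$ with respect to $G_\xi$. Integration over the compact form of $K'$ pairs the modules induced from $V$ and $V^\dagger$, and $u^0$ preserves this pairing. For real $y$, the operators $H(y)$ for $V$ and $V^\dagger$ are adjoint. For the terms containing $R$, this holds because $R(y)$ preserves $\mathrm{Lie}\,G_c$ and $R(y)\theta$ is symmetric. The last term of (9) is a real combination of products $X|_W\,(iX)|_V$ with $X\in\mathrm{Lie}\,G_c$ and $iX\in\mathrm{Lie}\,G_\xi$, so it has the same property. Hence $u$ preserves the pairing. ∎

**Proposition 5.** *For $V\in\mathcal H_\xi$ and $W\in\mathcal C$ we have $\Phi_\xi(V)\cdot W\cong\Phi_\xi(V\otimes W)$.*

*Proof.* Both functors send $N$ to $\mathrm{Ind}(V\otimes N\otimes W)$. Consider the equation $f'=\hbar H(y)f$ for the module $W$ along the positive imaginary axis. Let $T_N$ be the map $f_0\mapsto f_\infty$ defined by (4) and (10), with the principal branch of $y^{\hbar b_0}$. It is a natural isomorphism. Writing $\tilde u$ for the structure map of $\Phi_\xi(V\otimes W)$, we must check that
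$$
\tilde u_{N,W_1}\,T_{N\otimes W_1}=(T_N\otimes1)\,u_{N\otimes W,W_1}\,F(\gamma). \tag{12}
$$

Take the system of Proposition 4 with $W_2=W$, on the region $0<y_1<1$, $y_2\in i\mathbb R_{>0}$. Blowing up the origin again gives a pentagon. By Proposition 3(c), its sides $y_1=0$, $y_1=1$ and $y_2=0$ give $T_{N\otimes W_1}$, $T_N\otimes1$ and $u_{N\otimes W,W_1}$ respectively.

By Proposition 3(d), with the indices interchanged, the side $y_2=i\infty$ gives $\tilde u_{N,W_1}$. The convergence there is exponential and uniform in $y_1$ near $[0,1]$. So the limit (10) commutes with taking the coefficients (4) at $y_1=0$ and $y_1=1$.

On the exceptional side, equation (5) is continued from $y_1\ll|y_2|$ to $|y_2|\ll y_1$, with $y_2$ in the upper half plane. Deform this path to the real axis, with a small half turn of $y_2$ around $y_1$. This gives $F(\Psi^{-1}(1\otimes\beta)\Psi)=F(\gamma)$, and (12) follows. ∎

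## 7. Irreducibility and nonequivalence

Let $\mathcal H=\bigoplus_{\xi\in\Xi}\mathcal H_\xi$. Its objects are families $V=(V_\xi)$ with finitely many nonzero members. Put $\Phi(V)=\bigoplus\Phi_\xi(V_\xi)$.

**Theorem 2.** *Every subrepresentation of $\Phi(V)$, $V\in\mathcal H$, equals $\Phi(V')$ for a unique subobject $V'\subset V$. The functor $\Phi$ is fully faithful on $\mathcal H$. In particular, it sends nonequivalent irreducible modules to nonequivalent irreducible representations.*

*Proof.* Let $F'\subset F=\Phi(V)$ be a module subfunctor. Fix $L$, $N$ and a module $W$ over $G\rtimes\langle\theta\rangle$. We take the direct sums over $\xi$ of the spaces $E$ and of the operators $H(y)$, $\vartheta_0$, $\vartheta_1$. Consider the subspaces
$$
E_0=\mathrm{Hom}_K\big(L,F'(N\otimes W)\big),\qquad E_1=(u^0)^{-1}\,\mathrm{Hom}_K\big(L,F'(N)\otimes W\big)
$$
of $E$. By (11), the holonomy maps $E_0$ onto $E_1$. We first show that
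$$
E_0=E_1\quad\text{and}\quad H(y)E_0\subset E_0. \tag{13}
$$

The space $E_0$ is stable under the $K$-endomorphisms of $N\otimes W$. In particular it is stable under the residue $b_0$ and under $\vartheta_0$. Likewise $E_1$ is stable under the $K'$-endomorphisms of $L^*\otimes W$, hence under $b_1$ and $\vartheta_1$. Let $\tau_j\in\mathbb R$ be the trace of $b_j$ on $E_j$.

Choose solutions $f^{1},\dots,f^{k}$ whose coefficients $f_0$ in (4) form a basis of $E_0$. On the strip $0<\mathrm{Re}\,y<1$ put
$$
\sigma(y)=\Big(\sin\frac{\pi y}2\Big)^{-\hbar\tau_0}\Big(\cos\frac{\pi y}2\Big)^{-\hbar\tau_1}f^{1}(y)\wedge\dots\wedge f^{k}(y).
$$
By (4), $\sigma$ is holomorphic at $0$ and at $1$, hence near the whole closed strip.

Proposition 3(a) and the uniqueness of $\Gamma_j$ give $\Gamma_j(2j-y)=\vartheta_j\Gamma_j(y)\vartheta_j$ for $j=0,1$. The involution $\vartheta_j$ acts on the line $\bigwedge^kE_j$ by a sign. Therefore
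$$
\sigma(-y)=\pm\vartheta_0\sigma(y),\qquad\sigma(2-y)=\pm\vartheta_1\sigma(y).
$$
These reflections extend $\sigma$ to an entire function.

Since $\hbar\tau_j$ is imaginary, the scalar factors in $\sigma$ are bounded on the strip. The group generated by $\vartheta_0,\vartheta_1$ is relatively compact. So the Remark in Section 5 gives
$$
\|\sigma(y)\|\le\mathrm{const}\cdot(1+|\mathrm{Im}\,y|)^n
$$
on the whole plane, for some $n$. Thus $\sigma$ is a polynomial which is bounded on the real axis, and it is constant. The span of the vectors $f^j(y)$ is therefore independent of $y$. This proves (13).

The equality $E_0=E_1$ says that $F'$ is also a module subfunctor of $(F,u^0)$. Hence $F'(\mathbf 1)$ is a $K$-stable $\mathbb C[K\backslash G]$-submodule of the sections of homogeneous bundles over disjoint closed orbits. Such a submodule is given by $K_\xi$-submodules $V'_\xi\subset V_\xi$ of the fibres. Consequently
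$$
F'(N)=\bigoplus_\xi\mathrm{Ind}(V'_\xi\otimes N).
$$

All terms of (9) except the last act trivially on the factor $V_\xi$, so they preserve $E_0$. By (13) the last term preserves it too. Every irreducible $K_\xi$-module occurs in some $L$. Hence $(x_W,p_{V_\xi})$ preserves $V'_\xi\otimes W$. Taking $W$ faithful, we get $\mathfrak p_\xi V'_\xi\subset V'_\xi$. This proves the first assertion.

Finally, the graph of a morphism $\Phi(V)\to\Phi(\tilde V)$ is $\Phi(V')$ for some $V'\subset V\oplus\tilde V$. The projection $V'\to V$ is an isomorphism because $\Phi$ is exact and faithful. So the morphism comes from $\mathcal H$. ∎

## 8. Spherical representations

Let $P$ denote $\mathcal A$, regarded as a representation. For every representation $X$ we have $\mathrm{Hom}(P,X)=X^B$. So $P$ is projective, and its endomorphism algebra is $C=\mathcal A^B$, acting by left multiplication. By adjunction,
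$$
\mathrm{Hom}(P\cdot W,X)\cong(X\cdot W^*)^B\cong\mathrm{Hom}_B(W,X), \tag{14}
$$
naturally in $X$.

By (A) we have $\mathcal A\cong\bigoplus_{\lambda\in\Lambda}W_\lambda$. The algebra $C$ has the basis $\varphi_\lambda=f_{v_\lambda^*,v_\lambda}$, where $v_\lambda\in W_\lambda$ is an invariant unit vector.

**Proposition 6.** *The algebra $C$ is isomorphic to the algebra of $\widetilde{\mathcal W}$-invariant trigonometric polynomials on $\mathfrak a$. It acts on the spherical vector of $\Phi_\xi(J_\xi(\nu))$ by evaluation at $\hbar\nu-\xi$.*

*Proof.* Take $V=I_\xi(\nu)$ with any $\nu\in\mathfrak a$, and $N=L=\mathbf 1$, $W=W_\lambda$. Evaluation at the identity is a functional $\epsilon$ on $V$. It kills $\mathfrak g^\alpha V$ for $\alpha\in\Sigma_\xi^+$, and $\epsilon(Yv)=(\nu+\rho_\xi,Y)\,\epsilon(v)$ for $Y\in\mathfrak a$. The map $\epsilon\otimes1$ identifies $E$ with $W^M$. We compute $H(y)$ on this space.

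Let $e$ run over a basis of $\mathfrak g^\alpha$ which is orthonormal for the form $-(e,\theta e')$, and put $Q_\alpha=-\sum e^2$. Then
$$
(x_W,R(2y)\theta x_W)=\sum_{\alpha\in\Sigma\cup\{0\}}R(2y)|_{\mathfrak g^\alpha}\,Q_\alpha,
$$
where $Q_0$ is the contribution of the centralizer of $\mathfrak a$ to $(x_W,\theta x_W)$.

For $\alpha\in\Sigma_\xi^+$ put $p=e-\theta e$ and $k=e+\theta e$. Then $(p,p)=2$ and $\epsilon\circ p=-\epsilon\circ k$. Hence, on invariant vectors, $p|_V\,p|_W$ becomes the operator
$$
pk=e^2-(\theta e)^2-\alpha
$$
on $W$. The Cartan subspace contributes $\nu+\rho_\xi$. Summing, we find
$$
(x_W,p_V)=\nu-\tfrac12\sum_{\alpha\in\Sigma_\xi^+}(Q_\alpha-Q_{-\alpha}).
$$
The element $Q_\alpha$ has weight $2\alpha$. Comparing the coefficients of each $Q_\alpha$, we obtain
$$
H(y)=e^{\pi iy\xi}\big(H^0(y)+\pi i\nu\big)e^{-\pi iy\xi},
$$
where
$$
H^0(y)=\frac\pi2\cot\pi y\sum_{\alpha\in\Sigma\cup\{0\}}Q_\alpha-\frac{\pi i}2\sum_{\alpha\in\Sigma^+}(Q_\alpha-Q_{-\alpha})
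$$
does not depend on $\xi$ or $\nu$.

Substitute $f=e^{\pi iy\xi}g$. The factor $a^{-1}$ in $u^0$ cancels, and $u$ becomes the holonomy $\mathrm{Hol}_\zeta$ of the equation
$$
g'=(\hbar H^0(y)+\pi i\zeta)\,g,\qquad\zeta=\hbar\nu-\xi. \tag{15}
$$
By (7), the element $\varphi_\lambda$ acts on the spherical vector by the number
$$
\psi_\lambda(\zeta)=\langle\mathrm{Hol}_\zeta^{-1}v_\lambda,v_\lambda\rangle .
$$
Thus $\varphi_\lambda\mapsto\psi_\lambda$ is an algebra homomorphism from $C$ to functions on $\mathfrak a$.

For $\zeta=0$, the fundamental solution of (15) and its inverse are bounded on $(0,1)$. Variation of constants shows that $\psi_\lambda$ is entire and of exponential type.

Since $J_\xi(w\nu)\cong J_\xi(\nu)$ for $w\in\mathcal W_\xi$, the function $\psi_\lambda$ is invariant under the stabilizer of $-\xi$ in $\widetilde{\mathcal W}$, for every $\xi\in\Xi$. These stabilizers generate $\widetilde{\mathcal W}$. A periodic entire function of exponential type is a trigonometric polynomial. We therefore have a polynomial map
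$$
\psi=(\psi_{\omega_1},\dots,\psi_{\omega_r}):\ \mathfrak a/\widetilde{\mathcal W}=\mathbb C^r\to\mathbb C^r .
$$

By (B), the product $\varphi_\mu\varphi_\lambda$ is a nonzero multiple of $\varphi_{\mu+\lambda}$ plus lower terms. So the ordered monomials in $\varphi_{\omega_1},\dots,\varphi_{\omega_r}$ form a basis of $C$.

Because $P$ is projective, an irreducible $X$ with $X^B\ne0$ is determined by the $C$-module $X^B$. By Theorem 2, the representations $\Phi_\xi(J_\xi(\nu))$ attached to different points (2) are irreducible and nonequivalent. Hence $\psi$ is injective.

An injective polynomial map $\mathbb C^r\to\mathbb C^r$ is a polynomial automorphism [22]. So our homomorphism carries the basis of ordered monomials to a basis. ∎

**Proposition 7.** *For $L\in\mathcal M$, the $C$-module $P[L]=\mathrm{Hom}_B(L,P)$ is finitely generated and torsion free, of rank at most $\dim L^M$.*

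*Proof.* We have $P[L]=\bigoplus_{\lambda\in\Lambda}\mathrm{Hom}_B(L,W_\lambda)$. For $\lambda\in\Lambda$, the highest vector of the classical module $W_\lambda$ is $M$-fixed and $K$-cyclic. So the dimension $n_\lambda$ of the summand with index $\lambda$ is at most $\dim L^M$.

Order $\Lambda$ by height and then lexicographically. By (B), the leading part of multiplication by $\varphi_\mu$ maps the summand $\lambda$ injectively into the summand $\lambda+\mu$. Hence $P[L]$ is torsion free.

For each $k$, the set $\{\lambda:n_\lambda\ge k\}$ is an ideal of the monoid $\Lambda\cong\mathbb N^r$. It has finitely many minimal elements by Dickson's lemma. The summands indexed by these elements, for $1\le k\le\dim L^M$, generate $P[L]$.

The bound on the rank follows by comparing the dimensions of the parts of height at most $n$ in $P[L]$ and in $C$, as $n\to\infty$. ∎

**Proposition 8.** *For every maximal ideal $\mathfrak m\subset C$ and every $k\ge1$, the representation $P/\mathfrak m^kP$ belongs to the image of $\Phi$.*

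*Proof.* By Proposition 6 and (2), the ideal $\mathfrak m$ corresponds to a pair $(\xi,\nu)$ with $\nu$ real. Let $\mathfrak n\subset D_\xi$ be the maximal ideal of $\nu$, and put $V_k=P_\xi/\mathfrak n^kP_\xi\in\mathcal H_\xi$.

The generator of $V_k$ is an element of $V_k^{K_\xi}=\Phi(V_k)^B$. It defines a morphism $\pi_k:P\to\Phi(V_k)$. By Theorem 2 its image is $\Phi(V')$, where $V'$ contains the generator. Hence $\pi_k$ is surjective.

On invariants, $\pi_k$ is a surjection
$$
C\to V_k^{K_\xi}=D_\xi/\mathfrak n^k=\mathrm{End}\,V_k .
$$
For $c\in C$ we have $\pi_k\circ c=\Phi(\pi_k(c))\circ\pi_k$, since both sides agree on the generator of $P$. So this surjection is an algebra homomorphism, and $\pi_k$ is $C$-linear. For $k=1$ the kernel of the homomorphism is $\mathfrak m$.

In the limit we get a surjection $\widehat C_{\mathfrak m}\to\widehat D_{\xi,\mathfrak n}$ between regular local rings of dimension $r$. It is therefore an isomorphism.

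For each $L$, the completion of $P[L]$ at $\mathfrak m$ maps onto $\varprojlim\mathrm{Hom}_{K_\xi}(L,V_k)$. By (C), the target is free of rank $\dim L^M$. By Proposition 7, the source embeds in a free module of rank at most $\dim L^M$. So the map is an isomorphism. Reducing modulo $\mathfrak m^k$ gives $P/\mathfrak m^kP\cong\Phi(V_k)$. ∎

## 9. Classification theorems

**Theorem 3.** *The functor $\Phi$ is an equivalence from $\bigoplus_{\xi\in\Xi}\mathcal H_\xi$ onto the category of Harish-Chandra modules of $U_q(\mathfrak g_{\mathbb R})$.*

*Every irreducible representation of $U_q(\mathfrak g_{\mathbb R})$ is equivalent to $\Phi_\xi(V)$, for a unique $\xi\in\Xi$ and an irreducible $(\mathfrak g_\xi,K_\xi)$-module $V$ with real infinitesimal character, unique up to equivalence.*

*An irreducible $U'_q(\mathfrak k)$-type $L$ occurs in $\Phi_\xi(V)$ with multiplicity $\dim\mathrm{Hom}_{K_\xi}(L,V)$, where $k\in K_\xi$ acts on $L$ as $a_\xi^{-1}ka_\xi$.*

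*Proof.* The multiplicity formula holds by construction. Together with Theorem 2, it shows that $\Phi$ is a fully faithful functor into Harish-Chandra modules, and that its image is closed under quotients.

Let $X$ be a Harish-Chandra module. Since it is finitely generated, (14) gives a surjection $P\cdot W\to X$ for some $W$. The adjoint morphism $P\to X\cdot W^*$ is an element of the finite dimensional $C$-module $(X\cdot W^*)^B$. So it factors through a finite direct sum of quotients $P/\mathfrak m^kP$.

By Proposition 8, this sum is $\Phi(V)$ for some $V\in\mathcal H$. Hence $X$ is a quotient of $\Phi(V)\cdot W$, which is $\Phi(V\otimes W)$ by Proposition 5. So $X$ lies in the image of $\Phi$.

It remains to show that any irreducible $X$ has finite multiplicities. We use Godement's argument with polynomial identities. By adjunction and (14), the algebra $\mathrm{End}(P\cdot W)$ is isomorphic, as a left $C$-module, to $P[W^*\otimes W]$. By Proposition 7 it is a finite module over a commutative subalgebra, so it satisfies a polynomial identity. It also has countable dimension over $\mathbb C$. By Kaplansky's theorem, its simple modules are finite dimensional.

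Since $P\cdot W$ is projective, the module $\mathrm{Hom}(P\cdot W,X)=\mathrm{Hom}_B(W,X)$ over this algebra is simple or zero. Hence it is finite dimensional. ∎

Thus the Langlands classification for the groups $G_\xi$ lists the irreducible representations of $U_q(\mathfrak g_{\mathbb R})$. Their submodule lattices and extensions are the classical ones, and do not depend on $q$.

**Theorem 4.** *For $V\in\mathcal H_\xi$, induction gives a bijection between invariant Hermitian forms on $V$ and on $\Phi_\xi(V)$. A form is positive definite if and only if the corresponding form is. Consequently, the irreducible unitary representations of $U_q(\mathfrak g_{\mathbb R})$ are in bijection with the pairs $(\xi,V)$, where $\xi\in\Xi$ and $V$ is an irreducible unitary representation of $G_\xi$ with real infinitesimal character.*

*Proof.* An invariant sesquilinear form is a morphism to the Hermitian dual. By Theorems 1 and 2,
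$$
\mathrm{Hom}(V,V^\dagger)\cong\mathrm{Hom}\big(\Phi_\xi(V),\Phi_\xi(V)^\dagger\big).
$$
This isomorphism sends a form on $V$ to the induced forms on $\mathrm{Ind}(V\otimes N)$.

The form on $\mathrm{Hom}_{K_\xi}(L,V\otimes N)$ is the restriction of the tensor product form on $L^*\otimes V\otimes N$. Every irreducible $K_\xi$-module occurs in some $L$. So the induced forms are Hermitian, or positive definite, exactly when the original form is. The last assertion now follows from Theorem 3. ∎

For $SL(n,\mathbb R)$, the map $\xi\mapsto\exp2\pi i\xi$ identifies $\Xi$ with the set of conjugacy classes of $SU(n)$. This gives the following.

**Corollary 1.** *The irreducible unitary representations of $U_q(\mathfrak{sl}(n,\mathbb R))\supset U'_q(\mathfrak{so}_n)$ are parametrized by pairs consisting of*

(i) *a conjugacy class of $SU(n)$, with eigenvalue multiplicities $n_1,\dots,n_k$;*

(ii) *an irreducible unitary representation of $S(GL(n_1,\mathbb R)\times\dots\times GL(n_k,\mathbb R))$ with real infinitesimal character.*

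The representations in (ii) are obtained by restriction from Vogan's classification for $GL(m,\mathbb R)$ [25].

For $Spin(n,1)$ the alcove is an interval. The element $a_\xi^2$ is central at both ends. In the interior, $G_\xi=Spin(n-1)\times\mathbb R_{>0}$.

**Corollary 2.** *Let $n\ge4$. The unitary dual of the quantum Lorentz group $Spin(n,1)$ consists of*

(i) *the principal series, indexed by an irreducible representation of $Spin(n-1)$ and a point of an open interval;*

(ii) *two copies of the set of irreducible unitary representations of $Spin(n,1)$ with real infinitesimal character.*

*In particular, every complementary series and every discrete series representation occurs twice.*
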